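\documentclass[12pt,reqno]{amsart}
\usepackage[top=1in,bottom=1in,left=1.1in,right=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\norm}[1]{\|#1\|}
\allowdisplaybreaks

\title[Non-uniqueness from every initial datum]{Non-uniqueness from every initial datum for supercritical heat equations, up to the sharp power $d/(d-4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

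\begin{document}

\begin{abstract}
We study the equation
\begin{equation}\tag{NLH}
\partial_t u-\Delta u=|u|^{p-1}u,\quad p>1+\tfrac2d,
\end{equation}
on $\R^d$, $d\geq3$, in the supercritical spaces $L^q(\R^d)$, $1\leq q<d(p-1)/2$. We prove that every initial datum in every one of these spaces has a continuum of global mild solutions, provided that $d\leq4$ or $p<d/(d-4)$. The power $d/(d-4)$ cannot be increased: above it there are supercritical $q$ for which the zero solution is unique and some data have no solution of any sign. For every energy-supercritical power we also construct non-trivial solutions that are continuous in the energy space and compactly supported in time. The proof is an iteration in which lower-dimensional expanders, launched at staggered times, replace a jump of an approximate solution by smaller ones.
\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper is about the initial value problem
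\begin{equation}\label{Eq:Heat}
\begin{cases}
\partial_t u-\Delta u=|u|^{p-1}u,\\
u(0,\cdot)=u_0,
\end{cases}
\end{equation}
for a real-valued function $u$ on $[0,\infty)\times\R^d$, with $d\geq3$ and $p>1$. Our notion of solution is the one used by Glogi\'c, Hofmanov\'a, Lange and Luongo \cite{GHLL}.

\begin{definition}
Suppose that $1\leq q<\infty$, $u_0\in L^q(\R^d)$ and $0<T\leq\infty$. A function
\[
u\in C([0,T),L^q(\R^d))\cap L^p_{loc}((0,T)\times\R^d)
\]
is a \emph{mild $L^q$-solution} to \eqref{Eq:Heat} on $[0,T)$ if it takes the value $u_0$ at $t=0$ and satisfies the equation in the sense of distributions.
\end{definition}

Scaling singles out the exponent
\[
q_c:=\frac{d(p-1)}{2}.
\]
At and above $q_c$ the theory is classical; see \cite[Section 15]{QS}. Weissler \cite{Wei80} proved local existence for $q>q_c$ and for $q=q_c>1$. By his work and that of Brezis-Cazenave \cite{BC}, mild $L^q$-solutions are unique if $q\geq q_c$ and $q>p$. Uniqueness fails at $q=q_c=p$ \cite{NS,Ter}. Below $q_c$ there are two basic questions.

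The first is whether every $u_0\in L^q(\R^d)$ has a solution. Some non-negative data have no non-negative solution \cite{Wei80}, but this says nothing about solutions that change sign. The question is discussed in \cite{BC} and is recorded as open in \cite{GHLL}. Sign changes do matter. Below the energy-critical power
\[
p_c:=1+\frac{4}{d-2},
\]
Cazenave-Dickstein-Naumkin-Weissler \cite{CDNW} found sign-changing solutions for the data $\mu|x|^{-2/(p-1)}$, however large $\mu$ is.

The second question is which data have more than one solution. For $1+\frac2d<p<p_c$, Haraux-Weissler \cite{HW} showed that the zero datum does. They used a rapidly decaying expanding self-similar solution; see also Baras \cite{Bar} for bounded domains and Torebek \cite{Tor} for the endpoint $p=1+\frac2d$, $q=1$. Such expanders do not exist for $p\geq p_c$. By carrying out the program of Jia-\v{S}ver\'ak \cite{JS}, the authors of \cite{GHLL} obtained non-uniqueness for all $q<q_c$ and all $p$ between $1+\frac2d$ and the Joseph-Lundgren exponent $p_{JL}$. Their data have a specific self-similar singularity, and they point out that the mechanism appears to be non-generic in $L^q$.

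We answer both questions, for all data and all $q<q_c$, in the range
\begin{equation}\label{Eq:Range}
1+\frac2d<p<p_*:=
\begin{cases}
\infty&\text{if }d=3,4,\\[1mm]
\dfrac{d}{d-4}&\text{if }d\geq5.
\end{cases}
\end{equation}

\begin{theorem}\label{Thm:main}
Suppose that \eqref{Eq:Range} holds and that $1\leq q<q_c$. Then for every $u_0\in L^q(\R^d)$ there is a family $(u^\theta)_{\theta\in[0,1]}$ of mild $L^q$-solutions to \eqref{Eq:Heat} on $[0,\infty)$, no two of which agree on any interval $[0,T)$. Each of them is a classical solution on an open set of times of full measure.
\end{theorem}

This is a special case of a result for all powers. Define
\begin{equation}\label{Def:k}
k:=\max\Big\{j\in\{1,\dots,d\}~\Big|~j<\frac{2(p+1)}{p-1}\Big\},\qquad
q_*:=\min\{d,k+2\}\,\frac{p-1}{2}.
\end{equation}
If $p<p_*$, then $k\geq d-2$ and so $q_*=q_c$.

\begin{theorem}\label{Thm:general}
Let $p>1+\frac2d$.
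\begin{itemize}
\item[1.] The conclusion of Theorem \ref{Thm:main} holds whenever $1\leq q<q_*$.
\item[2.] If $p>p_c$, then for every non-empty open interval $I\subset(0,\infty)$ there is a non-trivial distributional solution $u\in C([0,\infty),H^1(\R^d)\cap L^{p+1}(\R^d))$ that vanishes for $t\notin I$.
\end{itemize}
\end{theorem}

Our last result shows that the restriction $p<p_*$ is not an artifact of the proof. Observe that $2p<q_c$ exactly when $p>p_*$.

\begin{theorem}\label{Thm:rigidity}
Let $p>1$ and $q<\infty$.
\begin{itemize}
\item[1.] If $q\geq2p$, then $u=0$ is the only mild $L^q$-solution with $u_0=0$.
\item[2.] If $2p\leq q<q_c$, then there is a compactly supported $u_0\in L^q(\R^d)$ that has no mild $L^q$-solution on any interval $[0,T)$.
\item[3.] If $q\geq p+1$, then $u=0$ is the only mild $L^q$-solution with $u_0=0$ that belongs to $L^\infty_{loc}((0,T),L^\infty(\R^d))$.
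\end{itemize}
\end{theorem}

\noindent We add a few comments.

\begin{remark}
In dimensions $3$ and $4$, Theorem \ref{Thm:main} covers every supercritical pair $(p,q)$. For $d\geq5$ and $p>p_*$, both existence for all data and non-uniqueness for all data fail when $2p\leq q<q_c$. We do not decide the range $q_*\leq q<2p$ for $p\geq p_*$. Its length is at most $(p-1)/2$, and it shrinks to zero as $p$ increases to one of the powers $\frac{j+2}{j-2}$ with $3\leq j<d-2$. For special singular data, \cite{GHLL} gives non-uniqueness in this range and beyond, as long as $p<p_{JL}$.
\end{remark}

\begin{remark}
If $p>p_c$, then $q_*>p+1$. By Theorem \ref{Thm:rigidity}, the range $p+1\leq q<q_*$ is out of reach for any construction of solutions that are bounded for positive times, such as those based on a single expander. Our solutions may be singular on a Cantor-type set of positive times, where they can gain energy. The role of $2p$, which is the exponent that guarantees the energy identity, is similar to that of the Onsager exponent in fluid dynamics.
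\end{remark}

\begin{remark}
Our building block is the expander of \cite{HW}, and we use its instability in similarity variables as in \cite{JS,GHLL}. The idea of concentrating errors on ever shorter time intervals comes from convex integration for the Navier-Stokes equations \cite{BCV,CL}. The transfer of a perturbation from small to large scales is akin to the cascades in \cite{CP,CDP,HQSZ}. Unlike these works, we rely on the comparison principle and on the growth of mass along an expander. Theorem \ref{Thm:rigidity} is a short application of the weighted energy of Giga-Kohn \cite{GK}.
\end{remark}

\subsection{Outline of the proof of the main result}
Put $\beta:=2/(p-1)$ and $n:=d-k$. We work with approximate solutions that satisfy the equation exactly, except for jumps at discrete times. A jump of height $\rho^{-\beta}$ that occupies $N$ cubes of side $\rho$ has $L^q$-norm $(N\rho^{d-\beta q})^{1/q}$. The goal is to replace it, within time $\rho^2$, by jumps for which this quantity is smaller.

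The tool is built in Section \ref{Sec:Expanders}. In dimension $k$ the power $p$ is energy-subcritical, so the Haraux-Weissler expander exists. Viewed as a function on $\R^d$, it is a tube of thickness $\sqrt t$ around an $n$-dimensional plane, and the mass of its cross-section grows like $t^{(k-\beta)/2}$. We show that a finite piece of such a tube can be launched on top of another solution by a jump of very small thickness $h$, and that it ends by depositing an essentially prescribed mass. The main obstacle is the instability of the tube.

In Section \ref{Sec:Step} we use many tubes to cancel a given jump up to a small remainder. Launching one tube takes a jump on about $h^{-n}$ cubes of side $h$. If all tubes were launched at once, we would gain only for $d-\beta q>n$, which forces $q<p+1$. However, a launch occupies a time interval of length only $h^2$. About $h^{-2}$ different launching times are therefore available, and the norm of $C([0,T),L^q)$ sees one of them at a time. This improves the condition to $d-\beta q>\max\{0,n-2\}$, that is, to $q<q_*$.

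In Section \ref{Sec:Iteration} we iterate this step and remove the jump altogether. In Section \ref{Sec:Data} we associate to any $u_0\in L^q$ a global approximate solution, by truncating at the times $4^j$, and then remove its jumps. Additional jumps produce different solutions. Section \ref{Sec:Rigidity} contains the proof of Theorem \ref{Thm:rigidity}.

\subsection{Notation and conventions}
We write $F(u):=|u|^{p-1}u$, $\norm{\cdot}_q$ for the norm of $L^q$, and $P(t)$ for the heat semigroup. The symbol $\lesssim$ hides a constant that depends only on $d$, $p$ and $q$. The equation is invariant under translations, under $u\mapsto-u$, and under the scaling $u\mapsto\rho^\beta u(\rho^2t,\rho x)$.

A \emph{bounded solution} on $[t_0,t_1]$ is a bounded function that satisfies Duhamel's formula
\begin{equation}\label{Eq:Duhamel}
u(t)=P(t-t_0)u(t_0)+\int_{t_0}^tP(t-s)F(u(s))\,ds.
\end{equation}
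Bounded solutions are classical for $t>t_0$, obey the comparison principle, and can be continued as long as they stay bounded. A \emph{solution on $(0,T]$} is a function that is a bounded solution on each compact subinterval. The difference $D=u-v$ of two bounded solutions satisfies $\partial_tD=\Delta D+cD$ with $0\leq c\leq p\max\{|u|,|v|\}^{p-1}$. Hence
\begin{equation}\label{Eq:Difference}
|D(t)|\leq\exp\Big(\int_{t_0}^t\norm{c(s)}_\infty\,ds\Big)P(t-t_0)|D(t_0)|.
\end{equation}
Also, $D(t)\geq P(t-t_0)D(t_0)$ if $D(t_0)\geq0$, and $D$ is continuous in $L^q$ if $D(t_0)\in L^q$, $q<\infty$. Finally, for $\la>0$,
\begin{equation}\label{Eq:Exp}
\Delta e^{-|x|/\la}\leq\la^{-2}e^{-|x|/\la}\ \text{ in distributions},\qquad P(t)e^{-|\cdot|/\la}\leq e^{t/\la^2}e^{-|\cdot|/\la}.
\end{equation}

\section{Forward self-similar solutions in lower dimensions}\label{Sec:Expanders}

\noindent From here until the end of Section \ref{Sec:Data}, we let $p>1+\frac2d$ and take $k$ from \eqref{Def:k}. Then
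\begin{equation}\label{Eq:k}
\beta<k<2+2\beta.
\end{equation}
Indeed, the first inequality is the assumption on $p$ if $k=d$, and otherwise $k\geq1+2\beta$. We write $x=(y,z)\in\R^k\times\R^n$. If $n=0$, the variable $z$ is absent.

\subsection{Expanders and ancient solutions}
For functions of $t$ and $y$ we use the similarity variables $\tau=\ln t$, $\xi=y/\sqrt t$. Writing $u=t^{-\beta/2}v(\tau,\xi)$ turns the equation into
\begin{equation}\label{Eq:Sim}
\partial_\tau v=L_0v+F(v),\qquad L_0:=\Delta_\xi+\tfrac12\xi\cdot\nabla_\xi+\tfrac\beta2.
\end{equation}
Condition \eqref{Eq:k} says that $p$ lies strictly between the Fujita and the Sobolev exponents of $\R^k$. The following result therefore applies.

\begin{proposition}[\cite{HW,PTW}]\label{Prop:HW}
Equation \eqref{Eq:Sim} has a positive stationary solution $U\in C^2(\R^k)$ with $U(\xi)\lesssim e^{-|\xi|^2/8}$.
\end{proposition}

We work in the Banach space
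\[
X:=\{f\in C(\R^k)~|~e^{|\xi|}f(\xi)\to0\text{ as }|\xi|\to\infty\},\qquad\norm{f}_X:=\sup_\xi e^{|\xi|}|f(\xi)|.
\]
The flow of $L_0$ is $S_0(\tau)f(\xi)=e^{\beta\tau/2}\big(P(e^\tau-1)f\big)(e^{\tau/2}\xi)$. By \eqref{Eq:Exp},
\[
|S_0(\tau)f(\xi)|\leq e^{\beta\tau/2+e^\tau-1}e^{-e^{\tau/2}|\xi|}\norm{f}_X.
\]
Since compactly supported functions are dense in $X$, this estimate implies that $S_0$ is a strongly continuous semigroup on $X$. Together with the Arzel\`a-Ascoli theorem, it also shows that $S_0(\tau)$ is compact for $\tau>0$.

\begin{lemma}\label{Lem:Ancient}
For $0<\eps<\norm{U}_X$ there is a solution $\tilde H$ to \eqref{Eq:Sim} on $(-\infty,0]$ such that $0\leq\tilde H\leq U$, $\norm{\tilde H(0)}_X=\eps$, and $\tilde H(\tau)$ converges in $X$ to some $\bar U$ as $\tau\to-\infty$.
\end{lemma}

\begin{proof}
Let $\theta\in(0,1)$, and let $v_\theta$ solve \eqref{Eq:Sim} with $v_\theta(0)=\theta U$. Since $\theta U$ is a supersolution, $v_\theta$ is non-increasing in $\tau$ and $0\leq v_\theta\leq\theta U$. By parabolic regularity and the decay of $U$, the functions $v_\theta(\tau)$ form a precompact subset of $X$. Hence $v_\theta(\tau)$ converges in $X$, as $\tau\to\infty$, to a stationary solution $U'$ with $0\leq U'\leq\theta U$.

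Let $W$ and $W'$ be the self-similar solutions with profiles $U$ and $U'$. As $k>\beta$, both tend to zero in $L^1(\R^k)$ as $t\to0$. Thus $W(t)=\int_0^tP(t-s)W(s)^p\,ds$, and the same holds for $W'$. So $W'\leq\theta W$ implies $W'\leq\theta^pW$. Iterating gives $U'=0$.

For $\theta$ close to $1$ there is therefore $\tau_\theta>0$ with $\norm{v_\theta(\tau_\theta)}_X=\eps$. By continuous dependence on the data, $\tau_\theta\to\infty$ as $\theta\to1$. Along a sequence $\theta\to1$, the functions $v_\theta(\tau_\theta+\cdot)$ converge to a solution $\tilde H$. It is monotone in $\tau$ and has precompact range in $X$, so it has a limit at $-\infty$.
\end{proof}

We denote by $H(t,y):=t^{-\beta/2}\tilde H(\ln t,y/\sqrt t)$ the corresponding solution on $(0,1]$. It starts out as an expander and has become small by time $1$.

\subsection{Linear theory}
The operator $L:=L_0+p\bar U^{p-1}$ is a bounded perturbation of $L_0$. It therefore generates a semigroup $S$ on $X$ that is compact for $\tau>0$. In particular, $L$ has finitely many spectral values in each right half-plane, and they are eigenvalues of finite multiplicity; see \cite[Sections III.1 and V.3]{EN}.

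Put $\gamma:=\min\{1,p-1\}$, and choose $\mu\in(0,\gamma\beta/2]$ that is not the real part of an eigenvalue. Let $\Pi$ be the spectral projection for the eigenvalues with real part above $\mu$. On its finite-dimensional range, $S$ extends to a group. There are $\nu,C>0$ and a positive integer $l$ such that
\begin{equation}\label{Eq:Dichotomy}
\norm{S(\tau)(1-\Pi)}\leq Ce^{(\mu-\nu)\tau},\quad
\norm{S(\tau)\Pi}\leq Ce^{l\tau},\quad
\norm{S(-\tau)\Pi}\leq Ce^{-(\mu+\nu)\tau}
\end{equation}
for $\tau\geq0$. For $t_1\in(0,1]$, let $Y$ be the space of continuous maps $v:(0,t_1]\times\R^n\to X$ with
\[
\norm{v}_Y:=\sup_{t,z}t^{-\mu}\norm{v(t,z)}_X<\infty.
\]

\begin{lemma}\label{Lem:Inverse}
There is a linear operator $\mathcal K:Y\to Y$, with norm bounded independently of $t_1$, such that $v=\mathcal Kf$ solves
\begin{equation}\label{Eq:Linear}
t\partial_tv=Lv+t\Delta_zv+f
\end{equation}
in the sense of Duhamel's formula on compact subintervals of $(0,t_1]$.
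\end{lemma}

\begin{proof}
The propagator of \eqref{Eq:Linear} is $S(\ln\frac ts)P_z(t-s)$, where $P_z$ is the heat semigroup in $z$. We cannot solve for the unstable part backwards in time, since $P_z(s)$ is not invertible. We use instead the approximate inverse
\[
B(s):=\sum_{i=0}^{l-1}(1-P_z(s))^i,\qquad 1-P_z(s)B(s)=(1-P_z(s))^l.
\]
In the supremum norm we have $\norm{B(s)}\leq2^l$ and
\begin{equation}\label{Eq:Gain}
\norm{P_z(t-s)(1-P_z(s))^l}\leq C(s/t)^l\quad\text{for }0<s\leq t.
\end{equation}
This is obvious for $t\leq2s$. For $t\geq2s$ it follows from $1-P_z(s)=-\int_0^s\Delta_zP_z(s')\,ds'$ and $\norm{\Delta_z^lP_z(t-s)}\leq C(t-s)^{-l}$. Now set
\[
\mathcal Kf(t):=\int_0^{t_1}\Gamma(t,s)f(s)\,\frac{ds}{s},
\]
where
\[
\Gamma(t,s):=
\begin{cases}
S(\ln\frac ts)P_z(t-s)\big[1-\Pi+\Pi(1-P_z(s))^l\big]&\text{if }t>s,\\[1mm]
-S(\ln\frac ts)\Pi P_z(t)B(s)&\text{if }t<s.
\end{cases}
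\]
As a function of $t$, the kernel solves the homogeneous equation on both sides of $t=s$, and it jumps there by the identity. So $\mathcal Kf$ solves \eqref{Eq:Linear}. By \eqref{Eq:Dichotomy} and \eqref{Eq:Gain}, for $\norm{f}_Y\leq1$,
\[
\norm{\mathcal Kf(t,z)}_X\leq C\int_0^t\Big[\Big(\frac ts\Big)^{\mu-\nu}+1\Big]s^{\mu-1}ds+C\int_t^{\infty}\Big(\frac ts\Big)^{\mu+\nu}s^{\mu-1}ds\leq C't^\mu.\qedhere
\]
\end{proof}

\subsection{Tubes on a background}
We now place $H$ on top of a small solution $b$, which may depend on all variables.

\begin{proposition}\label{Prop:Tube}
Let $H$ be as above and let $\eps'>0$. There is $\delta>0$ with the following property. For every solution $b$ on $(0,1]$ with $|b|\leq\delta$, there is $g_\infty\geq0$ such that $b+g_\infty$ is a solution on $(0,1]$ and
\begin{equation}\label{Eq:Tube}
|g_\infty(t,y,z)-H(t,y)|\leq\eps't^{-\beta/2}e^{-|y|/\sqrt t}.
\end{equation}
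\end{proposition}

\begin{proof}
We may assume that $\delta\leq\eps'$ and $p(2\eps')^{p-1}<(k-\beta)/2$. Write
\[
b=t^{-\beta/2}\tilde b(t,y/\sqrt t,z),\qquad g_\infty=H+t^{-\beta/2}v(t,y/\sqrt t,z).
\]
Then $|\tilde b|\leq\delta t^{\beta/2}$, and $v$ has to solve \eqref{Eq:Linear} with
\[
f=\mathcal N(v):=F(\tilde b+\tilde H+v)-F(\tilde b)-F(\tilde H)-F'(\bar U)v,
\]
where $\tilde H=\tilde H(\ln t)$. The derivative $F'$ is locally $\gamma$-H\"older continuous. Hence, for $|v|,|v'|\leq1$,
\begin{align*}
|\mathcal N(0)|&=\Big|\int_0^{\tilde H}\big(F'(\tilde b+s)-F'(s)\big)\,ds\Big|\lesssim\delta^\gamma t^{\gamma\beta/2}U,\\
|\mathcal N(v)-\mathcal N(v')|&\lesssim\big(\delta+|\tilde H-\bar U|+|v|+|v'|\big)^\gamma|v-v'|.
\end{align*}
Fix $t_1$ so small that $\tilde H$ is uniformly close to $\bar U$ for $t\leq t_1$. For small $\delta$, the map $\mathcal K\mathcal N$ is then a contraction on a small ball of $Y$, and its fixed point obeys $\norm{v}_Y\leq C\delta^\gamma$. By Gr\"onwall's inequality, $v$ continues to $[t_1,1]$ with $\sup_z\norm{v(t,z)}_X\leq C'\delta^\gamma$. This proves \eqref{Eq:Tube} for small $\delta$.

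It remains to check the sign. We have $\partial_tg_\infty=\Delta g_\infty+cg_\infty$ with $0\leq c\leq p(|b|+|g_\infty|)^{p-1}$. Where $g_\infty<0$, estimate \eqref{Eq:Tube} gives $c\leq\omega/t$ with $\omega:=p(2\eps')^{p-1}$. The negative part $g_-$ of $g_\infty$ is therefore a subsolution to $\partial_tg=\Delta g+\omega g/t$. Using \eqref{Eq:Tube} again,
\[
g_-(t)\leq(t/s)^{\omega}P(t-s)g_-(s)\leq C(t/s)^\omega(t-s)^{-k/2}s^{(k-\beta)/2}.
\]
Letting $s\to0$ yields $g_-=0$.
\end{proof}

Next we cut the tube down to finite size and start it at a small positive time. This is the form in which it will be used.

\begin{theorem}\label{Thm:Tube}
Given $\eta\in(0,1)$ and $K\geq1$, there are $\mm,\delta,A_0>0$ such that the following holds for $A\geq A_0$, $A^{-2K}\leq t_0\leq1$ and $T\geq2$. Let $b$ be a solution on $(0,T]$ with $|b|\leq\delta$ and $T|b|^{p-1}\leq\delta$. Then there is $g\geq0$ such that $b+g$ is a bounded solution on $[t_0,T]$ and
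\begin{gather}
g(t_0,x)\lesssim t_0^{-\beta/2}e^{-|y|/\sqrt{t_0}}\,\one_{[-A,A]^d}(x),\qquad\norm{g(t)}_\infty\lesssim\min\{t^{-\beta/2},t^{-k/2}\},\label{Eq:Tube_a}\\
\Big|\int_{\R^d}g(T)\,dx-\mm A^n\Big|\leq\eta\,\mm A^n,\qquad\norm{g(T)}_\infty\leq2\mm A^nT^{-d/2}.\label{Eq:Tube_b}
\end{gather}
\end{theorem}

\begin{proof}
Take $H$ from Lemma \ref{Lem:Ancient}, with $\eps\leq1$ small depending on $\eta$, and put $\mm:=2^n\int_{\R^k}H(1,y)\,dy>0$. Apply Proposition \ref{Prop:Tube} with $\eps'\leq\eps$ so small that $2^n\eps'\int_{\R^k}e^{-|y|}dy\leq\eta\mm/8$. Let $b+g$ be the solution with
\[
g(t_0)=\one_{\mathcal Q}\,g_\infty(t_0),\qquad\mathcal Q:=[-A,A]^d.
\]
By comparison, $0\leq g\leq g_\infty\lesssim t^{-\beta/2}e^{-|y|/\sqrt t}$ on $[t_0,1]$. This gives \eqref{Eq:Tube_a} up to time $1$. The coefficients $c$ in \eqref{Eq:Difference} are $O(1/t)$, and so
\[
g(1)\leq A^{CK}P(1-t_0)g(t_0),\qquad g_\infty(1)-g(1)\leq A^{CK}P(1-t_0)\big[\one_{\mathcal Q^c}\,g_\infty(t_0)\big].
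\]
Let $Z_\pm:=\{x~|~\max_i|z_i|\leq A\pm\sqrt A\}$. The decay of the heat kernel, and that of $g_\infty(t_0)$ in $y$, show that for large $A$
\[
\int_{\R^d\setminus Z_+}g(1)\,dx+\int_{Z_-}\big(g_\infty(1)-g(1)\big)\,dx\leq e^{-A/8}.
\]
The integral of $g_\infty(1)$ over $Z_+\setminus Z_-$ is $o(A^n)$. Hence \eqref{Eq:Tube} yields, for large $A$,
\begin{equation}\label{Eq:Mass1}
\Big|\int_{\R^d}g(1)\,dx-\mm A^n\Big|\leq\frac\eta4\,\mm A^n.
\end{equation}

Now let $t\geq1$. Since $g(1)\leq2\eps e^{-|y|}$, we have $P(t-1)g(1)\lesssim\eps t^{-k/2}$. As long as $g(t)\leq2P(t-1)g(1)$, the coefficient $c$ for the pair $b+g$, $b$ satisfies
\[
\int_1^t\norm{c(s)}_\infty\,ds\lesssim\delta+\eps^{p-1}\int_1^\infty s^{-k/\beta}\,ds.
\]
The last integral is finite by \eqref{Eq:k}. For small $\eps$ and $\delta$ the left-hand side is thus at most $\eta/4$. By continuity, $g$ exists up to time $T$ and
\[
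P(t-1)g(1)\leq g(t)\leq e^{\eta/4}P(t-1)g(1)\quad\text{for }1\leq t\leq T.
\]
Together with \eqref{Eq:Mass1}, this proves the remaining claims.
\end{proof}

\section{Replacing a jump by smaller ones}\label{Sec:Step}

\noindent In this section and the next two, we fix $1\leq q<q_*$ and set
\[
\kappa:=d-\beta q>\max\{0,n-2\},\qquad\sigma:=\frac{\kappa}{2(d-\beta)}\in(0,\tfrac12].
\]
We also fix $a_0\in(0,\frac14)$ so small that data bounded by $2a_0$ lead to solutions on $[0,1]$ that are bounded by $1$.

\begin{definition}\label{Def:Jump}
A \emph{jump} consists of numbers $t_*\in\R$, $\rho>0$ and $0<a\leq a_0$, a bounded solution $\bar u$ on the \emph{window} $I=[t_*,t_*+\rho^2]$, and a function $\phi$ on $\R^d$, such that
\[
|\bar u|\leq a_0\rho^{-\beta},\qquad|\phi|\leq a\rho^{-\beta},\qquad
N:=\sum_Q\bigg(\frac{\norm{\phi}_{L^\infty(Q)}}{a\rho^{-\beta}}\bigg)^{\sigma}<\infty.
\]
The sum runs over the cubes of the grid $\rho\Z^d$. We put $r:=\rho\,a^{1/(d-\beta)}$.
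\end{definition}

Here $\bar u(t_*)+\phi$ is the state just before the jump, and $N$ counts the cubes that the jump occupies. From the definition,
\begin{equation}\label{Eq:Jump_size}
\norm{\phi}_1\leq Nr^{d-\beta},\qquad\norm{\phi}_\infty\leq r^{-\beta},\qquad\norm{\phi}_q^q\leq Nr^\kappa.
\end{equation}
A \emph{broken solution} is a concatenation of finitely many bounded solutions, where at each time of discontinuity we take the value from the right. We say that its discontinuity at $t'$ \emph{is a jump}, with parameters $\rho'$, $a'$, $N'$, $r'$, if its restriction to $[t',t'+\rho'^2]$ and $\phi':=u(t'-)-u(t')$ satisfy Definition \ref{Def:Jump}. The following proposition is the heart of the paper.

\begin{proposition}\label{Prop:Step}
There are $N_0,C_0>0$, depending only on $d,p,q$, with the following property. For every jump there is a broken solution $u$ on $I$ that starts from $\bar u(t_*)+\phi$, equals $\bar u$ on the second half of $I$, and satisfies the following.
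\begin{itemize}
\item[1.] The discontinuities of $u$ are jumps. Their windows are disjoint, lie in the interior of $I$, and have total length at most $|I|/2$.
\item[2.] Each new jump obeys the first inequality below, and their sum obeys the second:
\begin{equation}\label{Eq:Contraction}
(N'+N_0)r'^{\,\kappa}\leq\tfrac12(N+N_0)r^\kappa,\qquad\sum N'r'^{\,d-\beta}\leq\tfrac12Nr^{d-\beta}.
\end{equation}
\item[3.] We have $|u-\bar u|\leq C_0r^{-\beta}$ and
\[
\sup_{t\in I}\norm{u(t)-\bar u(t)}_1+\norm{F(u)-F(\bar u)}_{L^1(I\times\R^d)}\leq C_0Nr^{d-\beta}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
By scaling we may take $t_*=0$ and $\rho=1$, so that $a=r^{d-\beta}$ and $r\leq1$. Let $b$ be the solution with $b(0)=\bar u(0)+\phi$. It is bounded by $1$ on $[0,1]$. Fix an integer $J\geq\max\{3d/\beta,dp\}$, and then $K\geq1$ such that
\begin{equation}\label{Eq:K}
K(k-\beta)>Jd,\qquad K(\kappa+2-n)>J(d+2)+2.
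\end{equation}
We will choose a small $\eta>0$, and after that a large integer $A$. Neither depends on the jump. The constants hidden in $\lesssim$, and the exponents in expressions $A^C$, depend on neither $\eta$ nor $A$. Put
\[
\ell:=A^{-J},\qquad\la:=\ell/A,\qquad h:=rA^{-K},\qquad N_0:=A^{2K}.
\]
The tubes will be spaced $\ell$ apart and launched with thickness $h$ before time $\la^2$.

\smallskip
\noindent\emph{Step 1: Choice of the tubes.}
Let $R_i$ be the cubes of the grid $\ell\Z^d$, with centers $x_i=(y_i,z_i)$. Set
\[
m_i:=-\int_{R_i}\phi\,dx,\qquad\mathcal I:=\{i~|~|m_i|>\eta a\ell^d\}.
\]
Then $|m_i|\leq a\ell^d$. For $i\in\mathcal I$, the cube $R_i$ lies in a unit cube $Q$ with $\norm{\phi}_{L^\infty(Q)}>\eta a$. Therefore
\begin{equation}\label{Eq:Count}
\#\mathcal I\leq\eta^{-\sigma}A^{Jd}N.
\end{equation}
With $\mm$ from Theorem \ref{Thm:Tube}, define $w_i$ for $i\in\mathcal I$ by $\mm A^nw_i^{d-\beta}=|m_i|$. Up to factors that depend on $\eta$, we have $w_i/r\approx A^{-(Jd+n)/(d-\beta)}$. The choices of $J$ and $K$ give $J+3<\frac{Jd+n}{d-\beta}<K$. So for large $A$,
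\[
h\leq w_i\leq r\la A^{-2}.
\]
There are at least $\frac14A^{2K-2J-2}$ multiples of $h^2$ in $(0,\la^2/2]$. We assign one of them, $t_i$, to each $i\in\mathcal I$, as evenly as possible. By \eqref{Eq:Count}, no time is used more than
\begin{equation}\label{Eq:Slots}
1+4\eta^{-\sigma}A^{J(d+2)+2-2K}N
\end{equation}
times.

We apply Theorem \ref{Thm:Tube} with $t_0=h^2/w_i^2$ and $T=(\la^2-t_i+h^2)/w_i^2$ to the background
\[
\operatorname{sgn}(m_i)\,w_i^\beta\,b(t_i-h^2+w_i^2t,\,x_i+w_ix).
\]
Its hypotheses hold for large $A$, since $w_i^\beta\leq\delta$ and $Tw_i^2\leq\la^2\leq\delta$. Undoing the scaling gives a function $g_i$, with the sign of $m_i$, such that $b+g_i$ is a bounded solution on $[t_i,\la^2]$ and
\begin{gather}
|g_i(t_i,x)|\lesssim h^{-\beta}e^{-|y-y_i|/h}\,\one_{\{|x-x_i|\leq r\la\}},\label{Eq:Seed}\\
\norm{g_i(t)}_\infty\lesssim h^{-\beta},\qquad\int_{t_i}^{\la^2}\norm{g_i(t)}_\infty^{p-1}dt\lesssim\ln A,\label{Eq:Potential}\\
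\Big|\int_{\R^d}g_i(\la^2)\,dx-m_i\Big|\leq\eta|m_i|,\qquad\norm{g_i(\la^2)}_\infty\lesssim aA^d.\label{Eq:Output}
\end{gather}
We set $g_i:=0$ for $t<t_i$.

By \eqref{Eq:Seed}, $\norm{g_i(t_i)}_1\lesssim h^{k-\beta}r^n\leq a$. By \eqref{Eq:Difference} and \eqref{Eq:Potential}, $|g_i(t)|\leq A^CP(t-t_i)|g_i(t_i)|$. In particular,
\begin{equation}\label{Eq:L1}
\norm{g_i(t)}_1\leq A^Ca.
\end{equation}
If $|x-x_i|\geq\ell/4=A\la/4$, the same bound gives $|g_i(t,x)|\leq A^Ca\la^{-d}e^{-|x-x_i|^2/(16\la^2)}$. Hence, with $\vartheta_i(x):=e^{-|x-x_i|/\la}$ and for large $A$,
\begin{equation}\label{Eq:Tail}
|g_i(t,x)|\leq e^{-A}a\,\vartheta_i(x)\quad\text{for }|x-x_i|\geq\ell/4,\qquad\text{and}\qquad\sum_{i\in\mathcal I}\vartheta_i\leq2.
\end{equation}

\smallskip
\noindent\emph{Step 2: Superposition.}
Let $u$ be the broken solution that starts from $b(0)$ and to which $g_i(t_i)$ is added at time $t_i$, for each $i\in\mathcal I$. We claim that it exists on $[0,\la^2]$, and that $E:=u-b-\sum_ig_i$ satisfies
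\begin{equation}\label{Eq:Error}
|E|\leq e^{-A/2}a\sum_{i\in\mathcal I}\vartheta_i.
\end{equation}
The function $E$ has no jumps, vanishes at $t=0$, and solves
\[
(\partial_t-\Delta)E=F\Big(b+\sum_ig_i+E\Big)-F(b)-\sum_i\big(F(b+g_i)-F(b)\big).
\]
Call $i\in\mathcal I$ \emph{near} $x$ if $|x-x_i|<\ell/4$. At most one index is near $x$. By \eqref{Eq:Tail}, the sum of $|g_i|$ over the other indices is at most $\Theta_0:=e^{-A}a\sum_i\vartheta_i$. So, as long as $|E|\leq1$,
\[
|(\partial_t-\Delta)E|\leq V(|E|+\Theta_0).
\]
Here $V(t,x):=V_i(t):=C_1(1+\norm{g_i(t)}_\infty^{p-1})$ if $i$ is near $x$, and $V(t,x):=C_1$ if no index is, where $C_1=C_1(p)$. Consider the barrier
\[
\Theta:=\sum_{i\in\mathcal I}\Theta_i,\qquad\Theta_i:=e^{-A}a\exp\Big(\frac t{\la^2}+4\int_0^tV_i(s)\,ds\Big)\vartheta_i.
\]
By \eqref{Eq:Potential}, the exponential factor lies between $1$ and $A^C$. By \eqref{Eq:Exp}, $(\partial_t-\Delta)\Theta_i\geq4V_i\Theta_i$. If $i$ is near $x$, then
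\[
\sum_{j\neq i}\frac{\Theta_j}{\Theta_i}\leq A^C\sum_{j\neq i}e^{-|x_j-x_i|/(2\la)}\leq1,
\]
so that $\Theta\leq2\Theta_i$. Whether or not some index is near $x$, we obtain
\[
(\partial_t-\Delta)\Theta\geq2V\Theta\geq V(\Theta+\Theta_0).
\]
The maximum principle gives $|E|\leq\Theta$. For large $A$ this implies \eqref{Eq:Error}. In particular $|E|\leq\frac12$, and the claim follows by continuity.

\smallskip
\noindent\emph{Step 3: Cancellation.}
We continue $u$ without jumps from time $\la^2$ to time $\frac12$. Let $D:=u-\bar u$. We will show that
\begin{equation}\label{Eq:Remainder}
\norm{D(\tfrac12-)}_\infty\lesssim\eta a,\qquad|D(\tfrac12-,x)|\lesssim\int_{\R^d}e^{-|x-x'|}|\phi(x')|\,dx'.
\end{equation}
Put $\psi:=\phi+\sum_{i\in\mathcal I}\one_{R_i}g_i(\la^2)$. By \eqref{Eq:Output}, \eqref{Eq:Tail} and the definition of $\mathcal I$, on every cube of the grid $\ell\Z^d$ we have
\[
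\int_{R_i}|\psi|\,dx\leq3a\ell^d,\qquad\Big|\int_{R_i}\psi\,dx\Big|\leq2\eta a\ell^d.
\]
Replacing the heat kernel on each $R_i$ by its value at the center, we get
\[
\norm{P(t)\psi}_\infty\lesssim a\big(\eta+\ell/\sqrt t\big)\quad\text{for }t\geq\ell^2.
\]
Next, $\norm{(b-\bar u)(\la^2)-P(\la^2)\phi}_\infty\lesssim\la^2a$. Together with \eqref{Eq:Tail} and \eqref{Eq:Error}, this shows that for large $A$
\[
\norm{D(\la^2)-\psi-(P(\la^2)-1)\phi}_\infty\leq\eta a.
\]
Also, $\norm{P(t)(P(\la^2)-1)\phi}_\infty\lesssim a\la^2/t$. Consequently $D_0(t):=P(t)D(\la^2)$ satisfies
\[
\norm{D_0(t)}_\infty\lesssim
\begin{cases}
aA^d&\text{for }0\leq t\leq\ell^2,\\
a(\eta+\ell/\sqrt t)&\text{for }t\geq\ell^2.
\end{cases}
\]
Since $\ell^2A^{dp}\to0$ as $A\to\infty$, it follows that for large $A$
\[
\int_0^{1}\big(\norm{D_0}_\infty+\norm{D_0}_\infty^p\big)\,dt\lesssim\eta a,\qquad\int_0^1\norm{D_0}_\infty^{p-1}dt\lesssim1.
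\]
We have $|F(u)-F(\bar u)|\lesssim|D|+|D|^p$. Hence $D_1(t):=D(\la^2+t)-D_0(t)$ obeys
\[
\norm{D_1(t)}_\infty\lesssim\eta a+\int_0^t\norm{D_1(s)}_\infty\,ds
\]
as long as $|D_1|\leq1$. For small $\eta$, Gr\"onwall's inequality shows that $u$ exists up to time $\frac12$ and that $|D_1|\lesssim\eta a$. This proves the first bound in \eqref{Eq:Remainder}.

It also gives $\int_{\la^2}^{1/2}\norm{u}_\infty^{p-1}dt\lesssim1$. So, by \eqref{Eq:Difference},
\begin{equation}\label{Eq:Late}
|D(t)|\lesssim P(t-\la^2)|D(\la^2)|\quad\text{for }\la^2\leq t<\tfrac12.
\end{equation}
Moreover,
\[
|D(\la^2)|\lesssim P(\la^2)|\phi|+\sum_{i\in\mathcal I}f_i,\qquad f_i:=\one_{R_i}|g_i(\la^2)|+e^{-A/2}a\vartheta_i.
\]
For large $A$ we have $\int e^{|x-x_i|}f_i\,dx\lesssim|m_i|\leq\int_{R_i}|\phi|\,dx$. At times in $[\frac14,\frac12]$ the heat kernel is bounded by a multiple of $e^{-|x|}$. The second bound in \eqref{Eq:Remainder} follows.

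\smallskip
\noindent\emph{Step 4: The new jumps.}
We set $u:=\bar u$ on $[\frac12,1]$. Let $C_2$ be the constant in the first bound of \eqref{Eq:Remainder}. If $C_2\eta\leq1$, the discontinuity at time $\frac12$ is a jump with $\rho'=\frac12$ and $a'=C_2\eta a$. Since $\sigma\leq1$, the second bound of \eqref{Eq:Remainder} gives
\[
\sum_{Q'}\norm{D(\tfrac12-)}_{L^\infty(Q')}^\sigma\lesssim\sum_Q\norm{\phi}_{L^\infty(Q)}^\sigma=Na^\sigma,
\]
where $Q'$ runs over the cubes of the grid $\frac12\Z^d$. Thus $N'\lesssim\eta^{-\sigma}N$ and $r'^{\,d-\beta}\lesssim\eta r^{d-\beta}$. By the definition of $\sigma$,
\[
(N'+N_0)r'^{\,\kappa}\lesssim\eta^{\sigma}(N+N_0)r^\kappa,\qquad N'r'^{\,d-\beta}\lesssim\eta^{1-\sigma}Nr^{d-\beta}.
\]
We now fix $\eta$ so small that both inequalities hold with the factor $\frac14$.

The other discontinuities occur at the launching times. By Steps 1 and 2, $|u|\lesssim h^{-\beta}$ on $[0,\la^2]$. Each of them is therefore a jump with $a'=a_0$ and $\rho'=ch$, for a fixed small $c\in(0,\frac12)$, and $r'\leq h$. All windows are disjoint, and their total length is at most $\la^2+\frac14$. This proves Claim 1.

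By \eqref{Eq:Seed}, each tube launched at a given time contributes at most a multiple of $(r/h)^n=A^{Kn}$ to $N'$. So \eqref{Eq:Slots} and the choice $N_0=A^{2K}$ yield
\[
(N'+N_0)r'^{\,\kappa}\lesssim\big(\eta^{-\sigma}A^{K(n-2-\kappa)+J(d+2)+2}+A^{-K\kappa}\big)(N+N_0)r^\kappa.
\]
Summing over all launching times and using \eqref{Eq:Count}, we also get
\[
\sum N'r'^{\,d-\beta}\lesssim\#\mathcal I\,A^{Kn}h^{d-\beta}\leq\eta^{-\sigma}A^{Jd-K(k-\beta)}Nr^{d-\beta}.
\]
By \eqref{Eq:K}, all the exponents of $A$ on the right-hand sides are negative. Fixing $A$ large proves Claim 2.

\smallskip
\noindent\emph{Step 5: Size of the modification.}
Constants may now depend on $\eta$ and $A$. On $[0,\la^2]$ we have
\[
|D|\leq\sum_{i\in\mathcal I}\one_{R_i}|g_i|+D',\qquad D':=|b-\bar u|+|E|+\Theta_0.
\]
Here $D'\leq C$ and $\norm{D'(t)}_1\leq CNa$, by \eqref{Eq:Difference}, \eqref{Eq:Count} and \eqref{Eq:Error}. By \eqref{Eq:Potential} and \eqref{Eq:L1}, each $g_i$ satisfies
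\[
|g_i|\leq Cr^{-\beta},\qquad\norm{g_i(t)}_1\leq Ca,\qquad\iint|g_i|^p\,dx\,dt\leq Ca.
\]
On $[\la^2,\frac12)$ we have $|D|\leq C$ by Step 3, and $\norm{D(t)}_1\leq CNa$ by \eqref{Eq:Late}. Since $\#\mathcal I\leq CN$ and $|F(u)-F(\bar u)|\lesssim|D|+|D|^p$, Claim 3 follows.
\end{proof}

\section{Removal of jumps}\label{Sec:Iteration}

\noindent Iterating Proposition \ref{Prop:Step} connects the two sides of a jump by an exact solution.

\begin{theorem}\label{Thm:Removal}
For every jump there is a function $u$ on $I\times\R^d$ with
\[
u-\bar u\in C(I,L^1(\R^d)\cap L^q(\R^d)),\qquad F(u)-F(\bar u)\in L^1(I\times\R^d),
\]
that satisfies \eqref{Eq:Duhamel} on $I$, starts from $\bar u(t_*)+\phi$, ends at $\bar u(t_*+\rho^2)$, and obeys
\begin{equation}\label{Eq:Cost}
\sup_{t\in I}\norm{u(t)-\bar u(t)}_q^q\lesssim(N+1)r^\kappa.
\end{equation}
It is a classical solution outside a closed set of times of measure zero.
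\end{theorem}

\begin{proof}
Let $u_{(0)}:=\bar u$, and let $\mathcal J_0$ consist of the given jump. We obtain $u_{(i+1)}$ from $u_{(i)}$ by applying Proposition \ref{Prop:Step} on the window of each jump in $\mathcal J_i$. This removes the old discontinuities. Let $\mathcal J_{i+1}$ be the set of the new jumps. The windows of $\mathcal J_i$ are disjoint and have total length at most $2^{-i}|I|$. By \eqref{Eq:Contraction},
\[
\max_{\mathcal J_i}N'r'^{\,\kappa}\leq2^{-i}(N+N_0)r^\kappa,\qquad\sum_{\mathcal J_i}N'r'^{\,d-\beta}\leq2^{-i}Nr^{d-\beta}.
\]
Each time lies in at most one window of $\mathcal J_i$. So Claim 3 of Proposition \ref{Prop:Step}, with interpolation between $L^1$ and $L^\infty$, gives
\begin{gather*}
\sup_{I}\norm{u_{(i+1)}-u_{(i)}}_q^q\lesssim2^{-i}(N+1)r^\kappa,\\
\sup_I\norm{u_{(i+1)}-u_{(i)}}_1+\norm{F(u_{(i+1)})-F(u_{(i)})}_{L^1(I\times\R^d)}\lesssim2^{-i}Nr^{d-\beta}.
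\end{gather*}
Hence $u_{(i)}-\bar u$ converges in $L^1\cap L^q$, uniformly on $I$, to a limit $u-\bar u$ that satisfies \eqref{Eq:Cost}. Moreover, $F(u_{(i)})-F(u)\to0$ in $L^1(I\times\R^d)$. By \eqref{Eq:Jump_size}, the jumps of $u_{(i)}$ tend to zero uniformly in $L^1\cap L^q$, so the limit is continuous.

For $i\geq1$ we have
\[
u_{(i)}(t)=P(t-t_*)(\bar u(t_*)+\phi)+\int_{t_*}^tP(t-s)F(u_{(i)}(s))\,ds-\sum_{\mathcal J_i,\ t'\leq t}P(t-t')\phi'.
\]
The last sum has $L^1$-norm at most $2^{-i}Nr^{d-\beta}$. Letting $i\to\infty$ shows that $u$ satisfies \eqref{Eq:Duhamel}. Finally, $u=u_{(i)}$ outside the windows of $\mathcal J_i$. This gives the values at the endpoints and the last assertion.
\end{proof}

\section{Arbitrary initial data: Proof of Theorems \ref{Thm:main} and \ref{Thm:general}}\label{Sec:Data}

\noindent Let $u_0\in L^q(\R^d)$. For $j\in\Z$ and a small $\eps=\eps(d,p,q)>0$, put
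\[
\rho_j:=2^j,\quad T_j:=\rho_j^2,\quad M_j:=a_j\rho_j^{-\beta},\quad
a_j:=
\begin{cases}
\eps&\text{if }q>1,\\
\eps(1+|j|)^{-\beta}&\text{if }q=1.
\end{cases}
\]
Then $M_{j-1}\leq4^\beta M_j$, and $M_j\to\infty$ as $j\to-\infty$. We write $\Lambda_Mf:=\max\{-M,\min\{f,M\}\}$ for truncation at height $M$.

\begin{lemma}\label{Lem:Truncated}
There is $\bar u\in L^\infty((0,\infty),L^q(\R^d))$ with the following properties. On each interval $[T_j,T_{j+1})$ it is a solution bounded by $2M_j$, and $\bar u(T_j)=\Lambda_{M_j}\bar u(T_j-)$. Moreover, $\bar u(t)\to u_0$ in $L^q$ as $t\to0$.
\end{lemma}

\begin{proof}
For $i\in\Z$, let $u_i$ start from $\Lambda_{M_i}u_0$ at time $T_i$. Let it solve the equation between the times $T_j$, and truncate it at height $M_j$ at each time $T_j>T_i$. If $\eps$ is small, then $u_i$ is defined on $[T_i,\infty)$ and $|u_i|\leq2M_j$ on $[T_j,T_{j+1})$.

For $M\geq0$, let $v_M$ be the solution with datum $\Lambda_Mu_0$. Choose $t(M)>0$ such that $M^{p-1}t(M)\leq\eps^{p-1}$ and $M_j\geq2M$ whenever $T_j\leq t(M)$. For $M=0$ we take $t(0)=\infty$. Then $|v_M|\leq2M$ up to time $t(M)$. We claim that
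\begin{equation}\label{Eq:Trace}
\norm{u_i(t)-v_M(t-T_i)}_q\lesssim\norm{u_0-\Lambda_Mu_0}_q\quad\text{for }T_i\leq t<t(M).
\end{equation}
By Kato's inequality, there are $C,C'$ depending only on $p$ such that
\[
D(t):=e^{-CM^{p-1}t}|u_i(t)-v_M(t-T_i)|
\]
satisfies $(\partial_t-\Delta)D\leq C'D^p$ between the times $T_j$. The truncations do not increase $D$. Also, $D(T_i)\leq|u_0-\Lambda_Mu_0|$, and $tD^{p-1}\leq4(3a_j)^{p-1}$ on $[T_j,T_{j+1})$.

If $q=1$, then $\int\norm{D}_\infty^{p-1}dt\lesssim\sum_ja_j^{p-1}<\infty$, and \eqref{Eq:Trace} follows. If $q>1$, consider
\[
\Psi(t,s):=s^q\big(1+C'(p-1)ts^{p-1}\big)^{-q/(p-1)},\qquad\partial_t\Psi+C's^p\partial_s\Psi=0.
\]
Where $ts^{p-1}$ is small enough, $\Psi$ is increasing and convex in $s$, and $s^q/2\leq\Psi\leq s^q$. So for small $\eps$, the function $\Psi(t,D)$ is a subsolution to the heat equation and does not increase at the times $T_j$. Hence $D(t)^q\leq2P(t-T_i)[D(T_i)^q]$, and \eqref{Eq:Trace} follows again.

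By parabolic regularity and a diagonal argument, $u_i(T_j-)$ converges locally uniformly for every $j$, along a sequence $i\to-\infty$. Then $u_i$ converges pointwise to a function $\bar u$ that solves the equation between the times $T_j$ and obeys the same bounds and the same truncation rule. By Fatou's lemma,
\[
\norm{\bar u(t)-v_M(t)}_q\lesssim\norm{u_0-\Lambda_Mu_0}_q\quad\text{for }0<t<t(M).
\]
The choice $M=0$ gives the bound in $L^q$. Letting first $t\to0$ and then $M\to\infty$ gives $\bar u(t)\to u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:general}]
Fix $\theta\in[0,1]$. We split $[T_j,T_{j+1}]$ into three windows of length $\rho_j^2$ and apply Theorem \ref{Thm:Removal} on each of them.

On $[T_j,2T_j]$ we use the solution $\bar u$ and $\phi_j:=\bar u(T_j-)-\bar u(T_j)$, with $a=2\cdot4^\beta a_j$. For small $\eps$, the pointwise bounds of Definition \ref{Def:Jump} hold. The number $N$ is at most the number of cubes that meet $\{|\bar u(T_j-)|>M_j\}$. Parabolic regularity gives $|\nabla\bar u(T_j-)|\lesssim M_j/\rho_j$. So in each of these cubes, $|\bar u(T_j-)|>M_j/2$ on a fixed proportion of the volume. Moreover, $a_j^{\kappa/(d-\beta)}\lesssim a_j^q$, since either $a_j$ is constant or $\kappa/(d-\beta)=q=1$. Therefore
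\begin{equation}\label{Eq:Small_cost}
Nr^\kappa\lesssim N\rho_j^dM_j^q\lesssim\int_{\{|\bar u(T_j-)|>M_j/2\}}|\bar u(T_j-)|^q\,dx.
\end{equation}
The right-hand side is finite. It tends to zero as $j\to-\infty$, because $\bar u(T_j-)\to u_0$ in $L^q$ and $M_j\to\infty$. Theorem \ref{Thm:Removal} connects $\bar u(T_j-)$ to $\bar u(2T_j)$.

Next, let $v_j^\theta$ be the solution on $[2T_j,3T_j]$ with
\[
v_j^\theta(2T_j)=\bar u(2T_j)+\theta\eps\rho_j^{-\beta}\one_{[0,\rho_j]^d}.
\]
For small $\eps$ it is bounded by $a_0\rho_j^{-\beta}$, and by \eqref{Eq:Difference},
\[
|v_j^\theta(t)-\bar u(t)|\lesssim\eps\rho_j^{-\beta}P(t-2T_j)\one_{[0,\rho_j]^d}.
\]
The passage from $\bar u$ to $v_j^\theta$ at time $2T_j$, and the passage back at time $3T_j$, are thus jumps with $\rho=\rho_j$, $a=a_0$ and $N\lesssim1$. Theorem \ref{Thm:Removal} connects $\bar u(2T_j)$ to $v_j^\theta(3T_j)$, and then $v_j^\theta(3T_j)$ to $\bar u(T_{j+1}-)$.

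Let $u^\theta$ be the concatenation of all these pieces. It is a distributional solution on $(0,\infty)\times\R^d$ and belongs to $C((0,\infty),L^q)\cap L^p_{loc}$. It is classical on an open set of times of full measure. By \eqref{Eq:Cost} and \eqref{Eq:Small_cost},
\[
\sup_{T_j\leq t<T_{j+1}}\norm{u^\theta(t)-\bar u(t)}_q\to0\quad\text{as }j\to-\infty.
\]
Hence $u^\theta(t)\to u_0$ in $L^q$ as $t\to0$. For every $j$, the function $u^\theta(3T_j)=v_j^\theta(3T_j)$ is strictly increasing in $\theta$. This proves Claim 1, and with it Theorem \ref{Thm:main}.

For Claim 2, let $p>p_c$ and choose $q\in(p+1,q_*)$. Note that $q<2p$ by \eqref{Eq:k}. Take $\bar u=0$ and $\theta=1$, and perform the above construction only on $[2T_0,4T_0]$. We obtain a non-trivial solution $u\in C([0,\infty),L^1\cap L^q)$ that vanishes outside this interval. Scaling and translation move its support into $I$.

Since $F(u)$ is bounded in $L^{q/p}$, Duhamel's formula shows that the Littlewood-Paley pieces of $u$ satisfy $\norm{\Delta_ju(t)}_{q/p}\leq C2^{-2j}$. We also have $\norm{\Delta_ju(t)}_q\leq C$. H\"older's inequality gives
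\[
\norm{\Delta_ju(t)}_2\leq C2^{-js},\qquad s:=\frac{q-2}{p-1}>1.
\]
So $u$ is bounded in $H^{s'}$ for some $s'>1$. As $u$ is continuous in $L^2$, it is continuous in $H^1$.
\end{proof}

\section{Rigidity: Proof of Theorem \ref{Thm:rigidity}}\label{Sec:Rigidity}

\noindent Let $u$ be a mild $L^q$-solution on $[0,T)$, and fix $t_0\in(0,T)$. Following \cite{GK}, we pass to backward similarity variables,
\[
w(s,\xi):=(t_0-t)^{\beta/2}u(t,\sqrt{t_0-t}\,\xi),\qquad s:=-\ln(t_0-t)\geq s_0:=-\ln t_0.
\]
Then $\partial_sw=\Delta w-\frac12\xi\cdot\nabla w-\frac\beta2w+F(w)$. With $d\varrho:=(4\pi)^{-d/2}e^{-|\xi|^2/4}d\xi$, set
\[
\mathcal E(s):=\int_{\R^d}\Big(\frac12|\nabla w|^2+\frac\beta4w^2-\frac{|w|^{p+1}}{p+1}\Big)d\varrho,\qquad\mathcal M(s):=\int_{\R^d}w^2\,d\varrho.
\]
Testing the equation with $\partial_sw$ and with $w$ leads to
\begin{equation}\label{Eq:GK}
\mathcal E'=-\int_{\R^d}(\partial_sw)^2\,d\varrho,\qquad\frac12\mathcal M'=-2\mathcal E+\frac{p-1}{p+1}\int_{\R^d}|w|^{p+1}d\varrho.
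\end{equation}

Suppose first that $q\geq2p$ and $u_0\in H^1$. Then $F(u)\in C([0,T),L^{q/p})$ with $q/p\geq2$. By uniqueness for the linear heat equation, $u$ satisfies Duhamel's formula. By maximal regularity, $\partial_tu$, $\nabla u$ and $\nabla^2u$ belong to $L^2+L^{q/p}$ on $(0,t_0)\times\R^d$. So every term in the equation for $w$ lies in $L^2_{loc}([s_0,\infty),L^2(d\varrho))$. It follows that $\mathcal E$ and $\mathcal M$ are locally absolutely continuous on $[s_0,\infty)$ and satisfy \eqref{Eq:GK}. Under the assumptions of Claim 3, the solution is classical for $t>0$, and \eqref{Eq:GK} holds on $(s_0,\infty)$.

In both cases $\mathcal E\geq0$. Indeed, if $\mathcal E(s_1)<0$, then \eqref{Eq:GK} and Jensen's inequality give $\mathcal M'\geq c(1+\mathcal M^{(p+1)/2})$ for $s\geq s_1$, with some $c>0$. Then $\mathcal M$ would blow up at a finite $s$, which is impossible because $u\in C([0,T),L^q)$.

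If $u_0=0$ and $q\geq2p$, then $\mathcal E(s_0)=0$. Hence $\mathcal E\equiv0$, so $\partial_sw=0$ and $w\equiv0$. As $t_0$ is arbitrary, this proves Claim 1.

In the setting of Claim 3, both $\mathcal M(s)$ and $\int|w(s)|^{p+1}d\varrho$ tend to zero as $s\to s_0$. Integrating the second identity in \eqref{Eq:GK} and using the monotonicity of $\mathcal E$, we find
\[
(s-s_0)\,\mathcal E(s)\leq\int_{s_0}^s\mathcal E(s')\,ds'=o(s-s_0)\quad\text{as }s\to s_0.
\]
Thus $\mathcal E\equiv0$ again, and $w\equiv0$.

For Claim 2, choose $\beta<\alpha<d/q$ and a cut-off $\chi\in C_c^\infty(\R^d)$ that equals $1$ near the origin. Put $u_0:=\chi|x|^{-\alpha}$. Since $2\alpha+2<\alpha(p+1)<\alpha q<d$, we have $u_0\in H^1\cap L^q$. Suppose that a mild $L^q$-solution with this datum exists. Then
\[
w(s_0,\xi)=B\,\chi(\sqrt{t_0}\,\xi)\,|\xi|^{-\alpha},\qquad B:=t_0^{(\beta-\alpha)/2}.
\]
As $t_0\to0$ we have $B\to\infty$, and there are $c_1,c_2>0$ such that
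\[
\mathcal E(s_0)=(c_1+o(1))B^2-(c_2+o(1))B^{p+1}\to-\infty.
\]
This contradicts $\mathcal E\geq0$ and completes the proof.\qed

\end{document}
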